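\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Polytopes with few vertices]{On the in- and circumradius of polytopes with few vertices and coverings of the sphere by $2n$ caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the circumradius of an $n$-dimensional polytope with $n+m$ vertices, or with $n+m$ facets, is at least $n/\sqrt m$ times its inradius, and we determine the equality cases. Hence, in every dimension, the regular crosspolytope gives the unique thinnest covering of the sphere by $2n$ equal caps. More generally, we prove the conjecture of B\"or\"oczky and Wintsche on coverings by $n+m$ caps whenever $m$ divides $n$ or $n\geq 10^5m^4$. The same approach settles the conjecture of Bezdek and Litvak on the vertex index of the ball and the conjecture of B\'ar\'any and F\"uredi on covering a simplex by cylinders.
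\end{abstract}

\maketitle

\section{Introduction}

Let $\B$ be the \emph{euclidean unit ball} of $\R^n$, $n\geq 2$. For a convex body $K\subset\R^n$, the \emph{circumradius} $R(K)$ is the least radius of a ball containing $K$, and the \emph{inradius} $r(K)$ is the greatest radius of a ball inside $K$. A \emph{cap} of radius $\varphi\in(0,\pi/2)$ with centre $q\in\mathbb S^{n-1}$ is the set $\{x\in\mathbb S^{n-1}:q^Tx\geq\cos\varphi\}$. Finitely many caps of radius $\varphi$ cover $\mathbb S^{n-1}$ if and only if the convex hull of their centres contains $(\cos\varphi)\B$.

Our goal is to find out how small $R(P)/r(P)$ can be for a polytope $P$ with few vertices, and thereby how thinly few caps can cover the sphere. The natural candidates are the following. Given $1\leq m\leq n$, split $\R^n$ into $m$ orthogonal subspaces whose dimensions $n_1,\dots,n_m$ differ by at most one. Inscribe a regular simplex in the unit sphere of each of them, and let $Q_{n,m}$ be the convex hull of these simplices. It has $n+m$ vertices, and $Q_{n,n}$ is the regular crosspolytope. The polar $Q_{n,m}^\circ$ is a product of regular simplices, all of whose vertices have norm
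\[
\rho_{n,m}:=\sqrt{n_1^2+\dots+n_m^2}.
\]
Thus $\rho_{n,m}^{-1}\B\subset Q_{n,m}\subset\B$. In 2003, B\"or\"oczky and Wintsche \cite{BoWi} proposed that this cannot be improved.

\begin{conj}\label{conj:BW}
Let $1\leq m\leq n$. If $n+m$ distinct caps of radius $\varphi$ cover $\mathbb S^{n-1}$, then $\cos\varphi\leq 1/\rho_{n,m}$. Equality holds only if the convex hull of the centres is congruent to $Q_{n,m}$.
\end{conj}

The case $m=1$ is classical, and $m=2$ is proved in \cite{BoWi}. The best known instance is $m=n$, which asks whether the crosspolytope gives the thinnest covering by $2n$ caps. It also appears in connection with the quantitative Steinitz theorem \cite{IvNa}. To our knowledge it has been confirmed only for $n\leq3$ (see Fejes T\'oth \cite{FT}), for $n=4$ by Dalla, Larman, Mani-Levitska and Zong \cite{DLMZ}, and for antipodal configurations by Borodachov \cite{Bo}. In general, Tikhomirov \cite{Tik} showed that $\cos\varphi\leq C\sqrt m/n$ for some absolute constant $C$. A theorem of Ball and Prodromou \cite{BaPr} yields $\cos\varphi\leq\sqrt{n+m}/n$ (see \cite{IvNa}), which for $2n$ caps is off by a factor $\sqrt2$.

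Our main result gives the optimal constant $C=1$. It does not require the two balls to be concentric.

\begin{thm}\label{thm:main}
Let $P\subset\R^n$ be an $n$-dimensional polytope with $n+m$ vertices or with $n+m$ facets. Then
\[
R(P)\geq\frac{n}{\sqrt m}\,r(P).
\]
Equality holds if and only if $m$ divides $n$ and $P$ is similar to $Q_{n,m}$ or to $Q_{n,m}^\circ$, respectively.
\end{thm}

\begin{cor}\label{cor:caps}
If $n+m$ distinct caps of radius $\varphi$ cover $\mathbb S^{n-1}$, then $\cos\varphi\leq\sqrt m/n$. Conjecture \ref{conj:BW} holds whenever $m$ divides $n$. In particular, $2n$ caps covering $\mathbb S^{n-1}$ have radius at least $\arccos(1/\sqrt n)$, with equality only if their centres are the vertices of a regular crosspolytope.
\end{cor}

If $\theta$ denotes the fractional part of $n/m$, then
\begin{equation}\label{eq:rho}
\rho_{n,m}^2=\frac{n^2}{m}+m\theta(1-\theta)\leq\min\left\{\frac{n^2}{m}+\frac m4,\ \frac98\cdot\frac{n^2}{m}\right\}.
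\end{equation}
So in all other cases Corollary \ref{cor:caps} misses the conjectured bound by a factor of at most $3/\sqrt8<1.061$. A stability argument closes this gap for every $m$ once the dimension is large.

\begin{thm}\label{thm:large}
Conjecture \ref{conj:BW} holds whenever $n\geq10^5m^4$.
\end{thm}

We do not prove Conjecture \ref{conj:BW} for the remaining pairs $(n,m)$.

Instead of fixing the number of vertices, one may charge each vertex by its distance from the origin. The \emph{vertex index} of $\B$ is the infimum of $\sum_j\|q^j\|$ over all finite sets of points $q^j$ whose convex hull contains $\B$. Bezdek and Litvak \cite{BeLi} conjectured that it equals $2n^{3/2}$ and proved this for $n=2,3$. Gluskin and Litvak \cite{GlLi} obtained the lower bound $\sqrt3\,n^{3/2}$.

\begin{thm}\label{thm:vein}
Let $Q$ be a polytope with vertices $q^1,\dots,q^N$ such that $\B\subset Q$. Then
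\[
\|q^1\|+\dots+\|q^N\|\geq2n^{3/2},
\]
with equality if and only if $Q$ is a regular crosspolytope circumscribed about $\B$.
\end{thm}

In their work on polytopes with few vertices, B\'ar\'any and F\"uredi \cite{BaFu} covered a simplex $S\subset\B$ by cylinders erected over its faces with $k$ vertices. They conjectured that the regular simplex needs the largest radius. Tinarrage \cite[Section 4.5]{Tin} recently confirmed this for $k\leq(n+1)/2$. We obtain it for every $k$.

\begin{thm}\label{thm:cylinders}
Let $S\subset\B$ be an $n$-simplex, $x\in S$, and $1\leq k\leq n$. Then there exist a face $F$ of $S$ with $k$ vertices and a point $y\in F$ such that $x-y$ is orthogonal to $F$ and
\[
\|x-y\|^2\leq\frac{n+1-k}{nk}\,\bigl(1-\|x\|^2\bigr).
\]
The bound is attained if $S$ is a regular simplex inscribed in $\B$ and $x=0$.
\end{thm}

Our use of balanced normals resembles the reduction by which Brandenberg and Gonz\'alez Merino \cite[Lemma 2.2]{BrGM} describe Blaschke-Santal\'o diagrams. By \cite[Theorem 2.3]{BrKo}, an optimal containment is witnessed by finitely many touching points whose outer normals have the origin in their convex hull. They keep only these data and prove their inequality for the simplices which the data determine. A single simplex, however, does not see the number of vertices. We use all boundary simplices of the polytope at once, with weights that balance their normals. Close to equality, these data fall apart into those of $m$ simplices. Estimating the trace of a second moment matrix is familiar from John's theorem and from \cite{BaPr}. The new step is to correlate the normal of a random boundary simplex with the indicator of its vertex set.

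Section \ref{sec:prelim} introduces the balanced data and proves the basic inequality for them. Section \ref{sec:split} shows when and how they split into simplices. Theorem \ref{thm:main}, Corollary \ref{cor:caps} and Theorem \ref{thm:large} are proved in Section \ref{sec:main}, and Theorems \ref{thm:vein} and \ref{thm:cylinders} in Section \ref{sec:further}.

\section{Notation and preliminary results}\label{sec:prelim}

We write $[N]=\{1,\dots,N\}$, $\one$ for the all-ones vector, and $I$ for the identity matrix. For a matrix $M$, let $\|M\|$ be its \emph{operator norm} and $\|M\|_F$ its \emph{Frobenius norm}. The \emph{polar} of $K$ is $K^\circ=\{a:a^Tx\leq1\text{ for all }x\in K\}$. All random variables are defined on finite probability spaces in which every outcome has positive probability.

A \emph{certificate} of size $N$ in $\R^n$ is a triple $(a,\chi,U)$. Here $a$ is a random vector in $\R^n$, $\chi$ is a random vector in $\{0,1\}^N$ with exactly $n$ ones, and $U$ is a fixed $N\times n$ matrix, such that
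\begin{equation}\label{eq:cert}
\E\,a=0\qquad\text{and}\qquad\E[a\chi^T]\,U=I.
\end{equation}
Since $\E[a\chi^T]\one=n\,\E\,a=0$, subtracting the same vector from all rows of $U$ gives a certificate again. The second equation shows that the values of $a$ span $\R^n$. Hence we may define
\[
W:=\bigl(\E[aa^T]\bigr)^{1/2}\qquad\text{and}\qquad w:=W^{-1}a.
\]
Then $\E\,w=0$, $\E[ww^T]=I$, $\E\|a\|^2=\tr W^2$, and
\begin{equation}\label{eq:white}
\E[w\chi^T]\,U=W^{-1}.
\end{equation}

Let $Q\subset\R^n$ be a polytope with vertices $q^1,\dots,q^N$ and with $0$ in its interior. Triangulate each facet without new vertices. Let $\mathcal T$ be the family of the $n$-element sets $J\subset[N]$ for which $F_J=\conv\{q^j:j\in J\}$ is one of the resulting simplices. Let $a^J$ be the outer normal of $F_J$, scaled so that $(a^J)^Tq^j=1$ for $j\in J$. The points $a^J$ are the vertices of $Q^\circ$. We choose $J\in\mathcal T$ at random with probability
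\[
\omega_J:=\frac{\vol(\conv(\{0\}\cup F_J))}{\vol(Q)},
\]
put $a=a^J$, let $\chi$ be the indicator vector of $J$, and let $U$ have the rows $q^1,\dots,q^N$. The weights $\omega_J$ are the normalized cone volumes. For simplicial $Q$ they are also the Wachspress coordinates of $0$ in $Q^\circ$ (cf.~\cite{Wa}). The next lemma is a restatement of two classical identities.

\begin{lem}\label{lem:cert}
The triple $(a,\chi,U)$ just defined is a certificate.
\end{lem}

\begin{proof}
Let $A_J$ be the area of $F_J$ and $\nu^J$ its outer unit normal. The hyperplane of $F_J$ has distance $1/\|a^J\|$ from $0$, so $A_J\nu^J=n\vol(Q)\,\omega_Ja^J$. The centroid of $F_J$ is $c^J=\frac1n\sum_{j\in J}q^j$. The divergence theorem, applied to constant and to linear vector fields, gives
\[
\sum_{J\in\mathcal T}A_J\nu^J=0\qquad\text{and}\qquad\sum_{J\in\mathcal T}A_J\nu^J(c^J)^T=\vol(Q)\,I.
\]
These are the two equations in \eqref{eq:cert}.
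\end{proof}

We call it the \emph{certificate of $Q$}. If all facets of $Q$ touch a ball about $0$, then $\E\,a=0$ is the touching condition used in \cite{BrGM}, with explicit coefficients. The following inequality is the core of the paper.

\begin{lem}\label{lem:key}
Let $(a,\chi,U)$ be a certificate of size $N=n+m$ in $\R^n$, $n\geq1$, such that all rows of $U$ have norm at most $1$. Put $t=n/m$ and $e=(1+t)\chi-t\one$. Then
\begin{equation}\label{eq:key}
\|W-\sqrt t\,I\|_F^2+\frac{t}{1+t}\,\E\|e-\sqrt t\,Uw\|^2\leq\E\|a\|^2-\frac{n^2}{m}.
\end{equation}
In particular, $\E\|a\|^2\geq n^2/m$. If equality holds in the latter, then $Ua=e$ for every outcome, $U^T\one=0$, $U^TU=\frac Nn I$, and all rows of $U$ are unit vectors.
\end{lem}

\begin{proof}
The vector $e$ has $n$ entries equal to $1$ and $m$ entries equal to $-t$. Together with \eqref{eq:white} and $\E\,w=0$, this gives
\begin{equation}\label{eq:e}
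\one^Te=0,\qquad\|e\|^2=n(1+t),\qquad\E[we^T]\,U=(1+t)W^{-1}.
\end{equation}
Moreover, $\E\|Uw\|^2=\tr(U^TU)\leq N$ and $tN=n(1+t)$. Hence
\[
\E\|e-\sqrt t\,Uw\|^2\leq2n(1+t)-2\sqrt t\,(1+t)\tr W^{-1},
\]
that is,
\[
\frac t{1+t}\,\E\|e-\sqrt t\,Uw\|^2\leq2nt-2t^{3/2}\tr W^{-1}.
\]
On the other hand, every $\sigma>0$ satisfies
\[
(\sigma-\sqrt t)^2\leq(\sigma-\sqrt t)^2\Bigl(1+\frac{2\sqrt t}{\sigma}\Bigr)=\sigma^2-3t+\frac{2t^{3/2}}{\sigma}.
\]
Summing over the eigenvalues of $W$, we get
\[
\|W-\sqrt t\,I\|_F^2\leq\E\|a\|^2-3nt+2t^{3/2}\tr W^{-1}.
\]
Adding the two estimates proves \eqref{eq:key}, since $nt=n^2/m$.

If $\E\|a\|^2=n^2/m$, then $W=\sqrt t\,I$ and $e=\sqrt t\,Uw=Ua$ for every outcome. Thus $\one^TUa=0$ always, and so $U^T\one=0$. The last equation in \eqref{eq:e} becomes $U^TU=\frac{1+t}{t}I=\frac NnI$. Its trace is $N$, which forces all rows to have norm $1$.
\end{proof}

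\section{Certificates that split into simplices}\label{sec:split}

In this section $Q$ has $N=n+m$ vertices and contains $0$ in its interior. We say that $Q$ \emph{splits} if $[N]$ can be partitioned into $m$ classes such that every $J\in\mathcal T$ omits exactly one index from each class.

The first lemma is a robust version of the fact that simple $0/1$-polytopes are products of simplices \cite{KaWo}. The second half of its proof is also known (cf.~\cite{Wi}), and we include it for completeness.

\begin{lem}\label{lem:split}
Suppose that for some $\tau>0$ we have
\[
\tfrac67\tau\leq1-(a^J)^Tq^j\leq\tfrac87\tau\qquad\text{for all }J\in\mathcal T\text{ and }j\notin J.
\]
Then $Q$ splits.
\end{lem}

\begin{proof}
The facet containing $F_J$ has no vertex $q^j$ with $j\notin J$. Hence $Q$ is simplicial and $Q^\circ$ is simple. The $j$th facet of $Q^\circ$ is cut out by $s_j(x)=1-x^Tq^j$, and it contains $a^J$ if and only if $j\in J$. Any two nonzero values of $s_j$ at vertices of $Q^\circ$ have ratio at most $4/3$.

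We first show that every $2$-face of $Q^\circ$ has at most four vertices. Suppose that a $2$-face has consecutive vertices $v^1,v^2,v^3,v^4$ and a further vertex $v$. Choose affine coordinates $(\xi,\eta)$ on it with $v^1=(1,0)$, $v^2=(0,0)$, $v^3=(0,1)$, and write $v^4=(\xi_4,\eta_4)$. The functions
\[
\eta,\qquad\xi,\qquad g=1-\eta+(\eta_4-1)\frac{\xi}{\xi_4}
\]
vanish on the edges $[v^1,v^2]$, $[v^2,v^3]$ and $[v^3,v^4]$, respectively. On this face, each of them is therefore a positive multiple of some $s_j$. Consequently $\eta_4\leq\frac43$, $\eta(v)\geq\frac34$, $0<\xi(v)/\xi_4\leq\frac43$, and $g(v)\geq\frac34g(v^2)=\frac34$. But the first three bounds give $g(v)\leq\frac14+\frac49<\frac34$, a contradiction.

For $J\in\mathcal T$ and $k\in J$, consider the edge at $a^J$ which leaves the $k$th facet. Let $\sigma_J(k)\notin J$ be the index of the new facet at its other end. Put $\sigma_J(j)=j$ for $j\notin J$. The fibres of $\sigma_J$ partition $[N]$ into $m$ classes, and $J$ omits exactly one index from each. Since the graph of $Q^\circ$ is connected, it suffices to show that adjacent vertices give the same partition.

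Let $j=\sigma_J(k)$ and $J'=(J\setminus\{k\})\cup\{j\}$. Then $\sigma_J$ maps $j$ and $k$ to $j$, while $\sigma_{J'}$ maps both to $k$. Both maps fix the indices outside $J\cup J'$. For $l\in J\cap J'$, consider the $2$-face determined by the facets in $J\setminus\{k,l\}$. Three consecutive edges of it lie in the facets $k,l,j$. If it is a triangle, then $\sigma_J(l)=j$ and $\sigma_{J'}(l)=k$. If it is a quadrilateral whose fourth edge lies in the facet $i$, then $\sigma_J(l)=\sigma_{J'}(l)=i\notin J\cup J'$. So $\sigma_{J'}$ arises from $\sigma_J$ by renaming the value $j$ as $k$, and the fibres agree.
\end{proof}

\begin{lem}\label{lem:blocks}
Suppose that $Q\subset\B$ splits, with classes of sizes $d_1+1,\dots,d_m+1$. Then the certificate of $Q$ satisfies
\[
\E\|a\|^2\geq d_1^2+\dots+d_m^2.
\]
If equality holds, then the classes are the vertex sets of regular simplices inscribed in the unit spheres of $m$ mutually orthogonal linear subspaces.
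\end{lem}

\begin{proof}
We have $\sum_id_i=n$, and $d_i\geq1$ because every index belongs to some $J$. Let $\chi^i$ and $U_i$ be the parts of $\chi$ and $U$ indexed by the $i$th class, and put $\Pi_i=\E[a(\chi^i)^T]\,U_i$. Since $\chi^i$ always has $d_i$ ones, $\E[a(\chi^i)^T]\one=0$. Thus $\Pi_i$ has rank at most $d_i$. As $\sum_i\Pi_i=I$, the ranges $E_i$ of the $\Pi_i$ have dimensions $d_i$ and form a direct sum. Moreover, $\Pi_i$ vanishes on $E_l$ for $l\neq i$.

Let $L_i$ be the orthogonal complement of $E_1+\dots+E_{i-1}$ in $E_1+\dots+E_i$, and let $P_i$ be the orthogonal projection onto $L_i$. The spaces $L_i$ are mutually orthogonal, and $\dim L_i=d_i$. We have $P_i\Pi_l=0$ for $l<i$ and $\Pi_lP_i=0$ for $l>i$. Therefore
\[
P_i=P_i\Pi_iP_i=\E[(P_ia)(\chi^i)^T]\,U_iP_i.
\]
So $(P_ia,\chi^i,U_iP_i)$ is a certificate of size $d_i+1$ in $L_i$. Lemma \ref{lem:key} gives $\E\|P_ia\|^2\geq d_i^2$, and summing over $i$ proves the inequality.

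In case of equality, Lemma \ref{lem:key} shows that $\|P_iq^j\|=1$, and hence $q^j\in L_i$, for all $j$ in the $i$th class. It also shows that $\frac{d_i}{d_i+1}U_iU_i^T$ is an orthogonal projection of rank $d_i$ in $\R^{d_i+1}$ which annihilates $\one$. It is thus the projection onto $\one^\perp$, so distinct points of the class have inner product $-1/d_i$.
\end{proof}

\section{Thinnest coverings -- proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:caps}]
Let $Q$ have $n+m$ vertices, contain $0$ in its interior, and lie in $z+\B$. We claim that its certificate satisfies
\begin{equation}\label{eq:claim}
\E\|a\|^2\geq\frac{n^2}{m},
\end{equation}
and that equality forces $z=0$, $m\mid n$, and $Q$ to be an orthogonal image of $Q_{n,m}$.

The inequality is Lemma \ref{lem:key}, applied with the rows $q^j-z$. In case of equality, that lemma gives $a^T(q^j-z)=e_j$ for all $j$ and all outcomes. Taking $j\in J$ we find $a^Tz=0$ for all outcomes, so $z=0$. Then $1-a^Tq^j=1+t$ for $j\notin J$, and $Q$ splits by Lemma \ref{lem:split}. Lemma \ref{lem:blocks} and the Cauchy-Schwarz inequality yield
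\[
\frac{n^2}{m}=\E\|a\|^2\geq\sum_{i=1}^md_i^2\geq\frac{n^2}{m}.
\]
Hence all $d_i$ equal $n/m$, and the equality case of Lemma \ref{lem:blocks} finishes the proof of the claim.

Now let $P$ have $n+m$ vertices. We may assume that $R(P)=1$ and $r(P)\B\subset P$. Then $\|a\|\leq1/r(P)$ for the certificate of $Q=P$. So \eqref{eq:claim} gives the inequality of the theorem and the necessity of the equality condition. The same argument, with $z=0$ and $\|a\|\leq1/\cos\varphi$, proves Corollary \ref{cor:caps}.

Next, let $P$ have $n+m$ facets. We may assume that $r(P)=1$ and $\B\subset P\subset c+R(P)\B$. Then $Q=P^\circ\subset\B$ has $n+m$ vertices, and $a$ takes its values in $P$. Since $\E\,a=0$, we obtain
\[
\frac{n^2}{m}\leq\E\|a\|^2=\E\|a-c\|^2-\|c\|^2\leq R(P)^2,
\]
and equality again determines $Q$.

Finally, if $m\mid n$, then $\rho_{n,m}=n/\sqrt m$. The inclusions $\rho_{n,m}^{-1}\B\subset Q_{n,m}\subset\B$ and their polars show that $Q_{n,m}$ and $Q_{n,m}^\circ$ attain equality.
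\end{proof}

For Theorem \ref{thm:large} we use the left-hand side of \eqref{eq:key}. It only controls averages over $\mathcal T$, so we have to turn it into information about every single facet.

\begin{proof}[Proof of Theorem \ref{thm:large}]
Let $Q\subset\B$ be the convex hull of the centres, and suppose that $\cos\varphi\geq1/\rho_{n,m}$. It suffices to show that $Q$ is an orthogonal image of $Q_{n,m}$. We use the certificate of $Q$ and the notation of Lemma \ref{lem:key}, and we put
\[
\delta=\frac12\sqrt{\frac mt},\qquad\alpha=\sqrt{\frac{1+t}{t}},\qquad f=e-\sqrt t\,Uw.
\]
Since $t\geq10^5m^3$, we have $m\delta\leq1/600$ and $\alpha\leq1+10^{-5}$. By \eqref{eq:rho}, every outcome satisfies
\begin{equation}\label{eq:abound}
\|a\|^2\leq\rho_{n,m}^2\leq nt+\frac m4\leq nt(1+\delta^2).
\end{equation}
Hence \eqref{eq:key} gives
\begin{equation}\label{eq:close}
\|W-\sqrt t\,I\|_F\leq\frac{\sqrt m}2=\delta\sqrt t\qquad\text{and}\qquad\bigl(\E\|f\|^2\bigr)^{1/2}\leq\alpha\delta\sqrt t.
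\end{equation}
In particular, all eigenvalues of $W$ are at least $(1-\delta)\sqrt t$.

We first bound $\|U\|$. Write $\|U\|=\alpha\gamma$, and let $y$ be a unit vector with $\|Uy\|=\|U\|$. By \eqref{eq:e},
\[
(1+t)\,y^TW^{-1}y=\sqrt t\,\|Uy\|^2+\E\bigl[(y^Tw)(f^TUy)\bigr].
\]
Using \eqref{eq:close}, $\E(y^Tw)^2=1$, and the Cauchy-Schwarz inequality, we get
\[
\alpha^2\sqrt t\,\gamma^2\leq\frac{\alpha^2\sqrt t}{1-\delta}+\alpha^2\sqrt t\,\delta\gamma.
\]
Thus $\gamma(\gamma-\delta)\leq1/(1-\delta)$, which implies $\gamma\leq1/(1-\delta)$.

Next, consider $\Delta=e-Ua$. Its entries are
\begin{equation}\label{eq:Delta}
\Delta_j=0\quad\text{for }j\in J,\qquad\Delta_j=(1-a^Tq^j)-(1+t)\quad\text{for }j\notin J.
\end{equation}
From $\Delta=f+U(\sqrt t\,I-W)w$ and \eqref{eq:close} we obtain
\[
\bigl(\E\|\Delta\|^2\bigr)^{1/2}\leq\alpha(1+\gamma)\frac{\sqrt m}{2}\leq1.01\sqrt m.
\]
Let $b=U^T\one$. Then $a^Tb=-\one^T\Delta$, and $\Delta$ has at most $m$ nonzero entries. Therefore
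\[
(1-\delta)\sqrt t\,\|b\|\leq\|Wb\|=\bigl(\E(a^Tb)^2\bigr)^{1/2}\leq1.01\,m.
\]
Together with \eqref{eq:abound}, this shows that every outcome satisfies
\[
|a^Tb|\leq1.03\,m^{3/2}\sqrt t=2.06\,mt\delta.
\]

Now fix any $J\in\mathcal T$. Since $\chi^TUa=n$, we have $e^TUa=n(1+t)-t\,a^Tb$. Hence
\[
\begin{split}
\|\Delta\|^2&=\|Ua\|^2-n(1+t)+2t\,a^Tb\\
&\leq n(1+t)\left(\frac{1+\delta^2}{(1-\delta)^2}-1\right)+4.12\,mt^2\delta\\
&\leq7m\delta\,(1+t)^2<\frac{(1+t)^2}{49}.
\end{split}
\]
By \eqref{eq:Delta}, Lemma \ref{lem:split} applies with $\tau=1+t$, so $Q$ splits. Lemma \ref{lem:blocks} now gives
\[
\rho_{n,m}^2\geq\E\|a\|^2\geq\sum_{i=1}^md_i^2\geq\rho_{n,m}^2.
\]
The last step holds because, among integers with sum $n$, the sum of squares is least exactly when they differ by at most one. So the $d_i$ are the $n_i$ up to order, and the equality case of Lemma \ref{lem:blocks} identifies $Q$.
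\end{proof}

\section{The vertex index and coverings by cylinders}\label{sec:further}

\begin{proof}[Proof of Theorem \ref{thm:vein}]
Consider the certificate of $Q$. Since $\B\subset Q$, we have $\tr W^2=\E\|a\|^2\leq1$. Hence $\tr W\leq\sqrt n$ and $\tr W^{-1}\geq n^2/\tr W\geq n^{3/2}$. Taking traces in \eqref{eq:white}, and using $\E\,w=0$ and $\E(w^Tq^j)^2=\|q^j\|^2$, we get
\[
n^{3/2}\leq\tr W^{-1}=\sum_{j=1}^N\E\Bigl[\bigl(\chi_j-\tfrac12\bigr)w^Tq^j\Bigr]\leq\frac12\sum_{j=1}^N\|q^j\|.
\]

If equality holds, then $W=I/\sqrt n$ and $w^Tq^j=(2\chi_j-1)\|q^j\|$ for all $j$ and all outcomes. Taking expectations gives $\E\chi_j=\frac12$, so $N=2n$. Taking an outcome with $j\in J$ gives $\|q^j\|=\sqrt n\,a^Tq^j=\sqrt n$. Thus $\B\subset Q\subset\sqrt n\,\B$, and by Theorem \ref{thm:main}, $Q$ is a regular crosspolytope with inball $\B$. The converse is immediate.
\end{proof}

We now turn to Theorem \ref{thm:cylinders}. As in \cite{BaFu}, we pass from a face to its boundary one dimension at a time. As in Maurey's empirical method and in \cite{Tin}, we do so at random while preserving the mean. The balanced facet normals of a simplex provide the right step.

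Let $S=\conv\{p^0,\dots,p^n\}$. For $x\in S$ with barycentric coordinates $\lambda_j$, put
\[
V(x):=\sum_j\lambda_j\|p^j-x\|^2=\sum_j\lambda_j\|p^j\|^2-\|x\|^2.
\]
Since $V+\|\cdot\|^2$ is affine, every random point $Y\in S$ with mean $x$ satisfies
\begin{equation}\label{eq:variance}
\E\|Y-x\|^2=V(x)-\E\,V(Y).
\end{equation}

\begin{lem}\label{lem:step}
Let $x$ lie in the relative interior of an $\ell$-dimensional face $G$ of $S$, $\ell\geq1$. Then there is a random point $Y$ in the relative boundary of $G$ with $\E\,Y=x$ and $\E\|Y-x\|^2\leq V(x)/\ell^2$.
\end{lem}

\begin{proof}
After a rigid motion we may assume that $x=0$ and $G=\conv\{p^0,\dots,p^\ell\}\subset\R^\ell$. The $j$th barycentric coordinate on $G$ has the form $y\mapsto\lambda_j(1-(u^j)^Ty)$, where $u^j$ is an outer normal of the facet opposite to $p^j$. These functions add up to $1$, and the $j$th equals $1$ at $p^j$. Hence
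\[
\sum_{j=0}^\ell\lambda_ju^j=0\qquad\text{and}\qquad\sum_{j=0}^\ell\lambda_j(u^j)^Tp^j=-\ell.
\]
By the Cauchy-Schwarz inequality, $\sum_j\lambda_j\|u^j\|^2\geq\ell^2/V(x)$.

Let $t_ju^j$, with $t_j>0$, be the point where the ray in direction $u^j$ leaves $G$. Then $t_j\|u^j\|^2\leq1$. Let $Y=t_ju^j$ with probability proportional to $\lambda_j/t_j$. Then $\E\,Y=0$ and
\[
\E\|Y\|^2=\frac{\sum_j\lambda_jt_j\|u^j\|^2}{\sum_j\lambda_j/t_j}\leq\frac1{\sum_j\lambda_j\|u^j\|^2}\leq\frac{V(x)}{\ell^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cylinders}]
Put $Y_n=x$, and define $Y_{\ell-1}$ from $Y_\ell$ for $\ell=n,n-1,\dots,k$ as follows. If $Y_\ell$ lies in the relative interior of an $\ell$-dimensional face, apply Lemma \ref{lem:step}. Otherwise let $Y_{\ell-1}=Y_\ell$. Then $Y_{\ell-1}$ has mean $x$ and lies in a face of dimension $\ell-1$. By \eqref{eq:variance}, applied conditionally on $Y_\ell$, we have $\E\,V(Y_{\ell-1})\geq(1-\ell^{-2})\,\E\,V(Y_\ell)$. Using \eqref{eq:variance} once more,
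\[
\E\|Y_{k-1}-x\|^2\leq\Bigl(1-\prod_{\ell=k}^n\bigl(1-\ell^{-2}\bigr)\Bigr)V(x)=\frac{n+1-k}{nk}\,V(x).
\]
Moreover, $V(x)\leq1-\|x\|^2$ because $S\subset\B$. Hence a point $y$ nearest to $x$ in the union of the faces with $k$ vertices satisfies the claimed bound.

Let $G$ be the face containing $y$ in its relative interior. If $G$ has $k$ vertices, then $x-y$ is orthogonal to $F=G$. Otherwise each segment $[y,p^j]$ lies in a face with $k$ vertices, so $(x-y)^T(p^j-y)\leq0$ for all $j$. Averaging with the barycentric coordinates of $x$ gives $x=y$, and any face with $k$ vertices containing $G$ will do.

In the regular simplex, the point of a face with $k$ vertices nearest to $0$ is its centroid, whose squared norm is $(n+1-k)/(nk)$.
\end{proof}

\begin{rem}
Affine maps preserve the numbers of vertices and facets. So Theorem \ref{thm:main} also says that a polytope with $n+m$ vertices or facets has Banach-Mazur distance at least $n/\sqrt m$ from $\B$. By Carath\'eodory's theorem, Theorem \ref{thm:cylinders} implies that for $X\subset\B$ and $k\leq n$, each point of $\conv(X)$ lies within $\sqrt{(n+1-k)/(nk)}$ of a convex combination of at most $k$ points of $X$.
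\end{rem}

\begin{rem}
Lemma \ref{lem:blocks} proves Conjecture \ref{conj:BW}, for all $n$ and $m$, among the configurations whose convex hull splits. What remains open is to exclude the other combinatorial types when $m\geq3$ does not divide $n$ and $n<10^5m^4$. The smallest such case is that of seven caps on $\mathbb S^3$.
\end{rem}

\end{document}
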